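# Quasiconformal rotation and stretching at the critical exponent: a maximal function bound and sharp Hausdorff measure estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Astala, Iwaniec, Prause and Saksman proved that $|f_z^\beta|$ is locally integrable when $f$ is a planar $K$-quasiconformal map and $\beta$ lies inside a critical ellipse. From this they found the maximal dimension of the sets with prescribed stretching and rotation. We prove that on the closed ellipse all these powers are bounded, simultaneously and at every scale, by the Hardy–Littlewood maximal function of a single finite measure. This gives the endpoint weak-type inequality. It also replaces the dimension bounds by Hausdorff measure bounds that are optimal, up to constants, for every gauge function. In the case of pure stretching it extends the distortion theorem for Hausdorff measures to all gauges.

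## 1. Introduction

Fix $K>1$ and put $k=(K-1)/(K+1)$. A $K$-quasiconformal map $f:\mathbb C\to\mathbb C$ is *normalized* if $f(0)=0$ and $f(1)=1$. The function
$$\mathcal L_f(z,w)=\log\frac{f(z)-f(w)}{z-w}$$
has a continuous branch on $\{z\ne w\}$ [AIPS, Prop. 2.1]. For normalized $f$ we take $\mathcal L_f(1,0)=0$ and write
$$\ell(z,r)=\mathcal L_f(z+r,z).$$
The real part of $\ell$ measures stretching at scale $r$, and the imaginary part measures rotation. As in [AIPS], we define $\log f_z=\lim_{r\to0}\mathcal L_f(z+r,z)-\log(1+\mu_f(z))$ almost everywhere.

Let $\mathcal E=\{\beta\in\mathbb C:|\beta|+|\beta-2|\le 2/k\}$ be the closed critical ellipse. Define
$$N(x+iy)=\max_{\beta\in\mathcal E}\operatorname{Re}\beta(x+iy)=x+\frac1k\sqrt{x^2+(1-k^2)y^2},$$
$$W(z,r)=e^{N(\ell(z,r))}=\max_{\beta\in\mathcal E}\left|\Big(\frac{f(z+r)-f(z)}r\Big)^{\beta}\right|.$$

### Previously known results

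The main results of Astala, Iwaniec, Prause and Saksman [AIPS, Theorems 1.2, 5.1, 1.1] are the following.

* $|f_z^\beta|\in L^1_{\rm loc}$ for $\beta$ in the interior of $\mathcal E$. This fails on $\partial\mathcal E$.
* Let $\lambda=\alpha(1+i\gamma)$. The set of $z$ at which
$$\log(f(z+r)-f(z))=\lambda\log r+o(\log r)\tag{1.1}$$
along some sequence $r\to0$ has dimension at most
$$F_K(\alpha,\gamma)=1+\alpha-\tfrac1k\sqrt{(1-\alpha)^2+(1-k^2)\alpha^2\gamma^2}=2-N(1-\lambda).$$
* For an $L$-bilipschitz map, the set of points with rotation rate $\gamma$ has dimension at most $2-\frac{2L}{L^2-1}|\gamma|$.

These dimensions are sharp. Later work at the critical dimension has produced examples. Hitruhin [H] found maps for which the set (1.1) has positive measure in that dimension, and Bongers [B] showed that the measure need not be $\sigma$-finite.

On $\partial\mathcal E$ there is a weighted integral bound [AIPS, Theorem 4.3]; see also [AFGKK]. Its weight vanishes wherever $|\mu_f|=k$.

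More is known for real $\beta$, which does not see rotation. Astala [A] proved $Df\in L^{2K/(K-1),\infty}_{\rm loc}$. Lacey, Sawyer and Uriarte-Tuero [LSU] proved the sharp distortion theorem for Hausdorff contents. Astala, Clop, Tolsa, Uriarte-Tuero and Verdera [ACTUV] proved it for Hausdorff measures. Their method treats gauges satisfying $\int_r^\infty h(s)s^{-3}ds\lesssim h(r)r^{-2}$, which excludes, as they note, gauges such as $r^2\log(1/r)$. The real Burkholder functional was recently shown to be quasiconvex, which settles Iwaniec's conjecture [A+]. We do not use that theorem.

### New results

Let $B(z,r)$ denote the closed disc. For a measure or nonnegative function $\nu$ put
$$M_r\nu(z)=\sup_{\rho\ge r}\frac{\nu(B(z,\rho))}{\pi\rho^2},\qquad M\nu=\sup_{r>0}M_r\nu .$$
Unless stated otherwise, $c,C>0$ depend only on $K$.

**Theorem 1.** *For every normalized $K$-quasiconformal map there is a probability measure $\nu$ such that*
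$$W(z,r)\le C\,M_r\nu(z)\qquad\text{for all } z\in\mathbb D,\ 0<r\le1 .$$
*In particular, $\max_{\beta\in\mathcal E}|f_z^\beta|\le C\,M\nu$ almost everywhere in $\mathbb D$.*

The weak $(1,1)$ inequality for $M$ gives the endpoint of the integrability theorem.

**Corollary 2.** *For all $t>0$,*
$$\big|\{z\in\mathbb D:\max_{\beta\in\mathcal E}|f_z^\beta|>t\}\big|\le C/t.$$
*In particular, $e^{b|\arg f_z|}$ is locally in weak $L^1$ at the critical value $b=4K/(K^2-1)$. For $L$-bilipschitz maps the same holds at $b=2L/(L^2-1)$.*

The last two statements are the cases $\beta=\pm ib$ and, with $K=L^2$, $\beta=1\pm ib$.

A *gauge* is a continuous increasing function $h$ on $(0,\infty)$ with $h(0+)=0$ such that $h(r)/r^2$ is nonincreasing and tends to $\infty$ as $r\to0$. No Dini condition is assumed.

**Theorem 3.** *For every gauge $h$ and every $t>0$,*
$$\frac ct\le\sup_f\ \mathcal H^h\Big\{z\in\mathbb D:\ \limsup_{r\to0}\frac{r^2W(z,r)}{h(r)}>t\Big\}\le\frac Ct ,$$
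*where $f$ ranges over normalized $K$-quasiconformal maps. The lower bound remains true if $W$ is replaced by $|e^{\beta\ell}|$ for any single $\beta\in\partial\mathcal E$.*

This contains the dimension bound of [AIPS]. Indeed, (1.1) gives $r^2W=r^{F_K(\alpha,\gamma)+o(1)}$ along a sequence, so the set (1.1) is $\mathcal H^{d}$-null whenever $0\le F_K(\alpha,\gamma)<d<2$. At the critical dimension itself we obtain the following.

**Corollary 4.**

(a) *Let $d=F_K(\alpha,\gamma)\in(0,2)$ and $\lambda=\alpha(1+i\gamma)$. For normalized $f$ and $A>0$,*
$$\mathcal H^d\Big\{z\in\mathbb D:\liminf_{r\to0}\big|\log(f(z+r)-f(z))-\lambda\log r\big|<A\Big\}\le Ce^{(1+1/k)A}.$$

(b) *Let $L>1$ and $b=2L/(L^2-1)$. For an orientation-preserving $L$-bilipschitz map $f$ of $\mathbb C$, let $\theta(z,r)=\operatorname{Im}(\mathcal L_f(z+r,z)-\mathcal L_f(1,0))$ be its rotation angle. For every gauge $h$ and every $s\in\mathbb R$,*
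$$\sup_f\ \mathcal H^h\Big\{z\in\mathbb D:\limsup_{r\to0}\Big(|\theta(z,r)|-\frac1b\log\frac{h(r)}{r^2}\Big)>s\Big\}\asymp e^{-bs},$$
*with constants depending only on $L$. In particular, for $0<\gamma<L-1/L$,*
$$\sup_f\ \mathcal H^{2-b\gamma}\Big\{z\in\mathbb D:\limsup_{r\to0}\big(|\theta(z,r)|-\gamma\log\tfrac1r\big)>s\Big\}\asymp e^{-bs}.$$

Thus $\sigma$-finiteness, which fails under (1.1) by [B], holds when the error term is $O(1)$.

Theorem 1 also goes beyond the known results for real $\beta$. Given a gauge $h$, define $h_K$ by
$$h_K(R(r))=h(r),\qquad R(r)=r^{1/K}h(r)^{(K-1)/2K}.$$

**Theorem 5.** *For every gauge $h$, every normalized $f$ and every $E\subset\mathbb D$,*
$$\mathcal H^{h_K}(f(E))\le C\max\{\mathcal H^h(E)^{1/K},\ \mathcal H^h(E)\}.$$

For $h=r^d$ we have $h_K=r^{2Kd/(2+(K-1)d)}$. In this case we recover the preservation of null sets [LSU] and of finite measure [ACTUV]. For $h\asymp r^2\log^a(1/r)$ with $a>0$, we get $h_K\asymp r^2\log^{a/K}(1/r)$.

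### Method and credits

We follow the scheme of Gehring and Reich [GR] and integrate an inequality for the Beurling transform along a quasiconformal flow. The main new ingredient is Proposition 7, an $L\log L$ inequality with leading constant exactly $1$ and a quadratic remainder. The remainder pays for the change of the maximal function along the flow.

Its proof uses partial balayage, a classical tool of potential theory [GS]. I recall an obstacle problem being used in place of the Calderón–Zygmund decomposition in work of Ouyang, Spector and Stockdale on Riesz transforms. A different variational truncation is the key step of [A+]. The examples in Section 7 adapt the disc-filling constructions of [U], [AIPS], [H] and [B].

## 2. Standard facts

We write $\langle u\rangle_B$ for the mean of $u$ over $B$. The Beurling transform $S$ is an isometry of $L^2(\mathbb C)$, and
$$S\bar\partial=\partial,\qquad \int \eta\,Sg=\int g\,S\eta,\qquad S(\overline{Sg})=\bar g .$$

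If $a\ge0$ and $y\in B=B(x,r)$, then $Ma(y)\le M(a\chi_{2B})(y)+4M_ra(x)$. The weak $(1,1)$ inequality therefore gives, with an absolute constant,
$$|\{y\in B: Ma(y)>t\,M_ra(x)\}|\le C|B|/t .\tag{2.1}$$

We use four facts about quasiconformal maps. For the first two see [AIM].

**(Q1)** $K$-quasiconformal maps of $\mathbb C$ are uniformly quasisymmetric, and the normalized ones form a compact family. By compactness, $|\mathcal L_f(z,w)-\mathcal L_f(z',w')|\le C$ whenever the four points lie in a disc of radius $2r$ and $|z-w|,|z'-w'|\ge r$.

**(Q2)** If $|\mu|\le k\chi_{3\mathbb D}$, the equation $F_{\bar z}=\mu F_z$ has a unique principal solution $F=z+O(1/z)$. These solutions form a compact family, and $|F(R\mathbb D)|\le\pi R^2$ for $R\ge3$. Almost everywhere convergence of the coefficients implies uniform convergence of the solutions. If $\mu$ is smooth, the solutions with coefficients $s\mu$, $0\le s\le1$, are diffeomorphisms, jointly smooth in $(s,z)$.

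For principal solutions we use the branch with $\mathcal L_F(z,w)\to0$ as $z\to\infty$. Continuation along a ray shows that $\mathcal L_F(z+r,z)$ is continuous in $F$ under uniform convergence.

**(Q3)** For $K$-quasiconformal $f:\mathbb C\to\mathbb C$ and $\beta$ interior to $\mathcal E$, we have $\langle|f_z^\beta|\rangle_{B(z,r)}\le C(K,\beta)|e^{\beta\mathcal L_f(z+r,z)}|$ [AIPS, Theorem 4.6]. We need only $\beta=\pm\varepsilon,\pm i\varepsilon$ for one small $\varepsilon$. These values give
$$\big\langle|\log f_z-\mathcal L_f(z+r,z)|\big\rangle_{B(z,r)}\le C .$$

**(Q4)** If $\varphi$ is conformal on a simply connected domain $\Omega\ne\mathbb C$, then $|\mathcal L_\varphi(x,w)-\mathcal L_\varphi(y,w)|\le10\rho_\Omega(x,y)$, where $\rho_\Omega$ is the hyperbolic distance [AIPS, Lemma 3.2].

## 3. An inequality for the Beurling transform

In this section $g$ is a bounded, compactly supported, complex-valued function, and $p=|g|$.

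**Lemma 6.** *There are bounded open sets $\Omega_s$, decreasing in $s\ge1$, and functions $g_s\in L^2$, depending measurably on $s$, with the following properties.*

(a) *$|g_s|\le s$. Almost everywhere outside $\Omega_s$ we have both $g_s=g$ and $Sg_s=Sg$.*

(b) *$s|\Omega_s|=\int_{\Omega_s}p$.*

(c) *The function $\tau(x)=\sup(\{1\}\cup\{s:x\in\Omega_s\})$ satisfies $\frac13Mp\le\tau\le\max(1,36Mp)$ everywhere.*

*Proof.* Choose $A>\max(1,\|g\|_\infty)$ and $R$ with $\operatorname{supp}g\subset B(0,R)$. Let $U$ be the compactly supported radial solution of
$$-\Delta U=A\chi_{B(0,R)}-\chi_{B(0,R\sqrt A)}.$$
It is radially nonincreasing, so $U\ge0$. Also $-\Delta U\ge p-1$. Let $D_0=2R\sqrt A\,\mathbb D$.

Let $v_s$ be the unique minimizer in $H^1_0(D_0;\mathbb C)$ of the strictly convex functional
$$\int\Big(\tfrac12|\nabla v|^2+s|v|-\operatorname{Re}(\bar gv)\Big),$$
and put $g_s=g+\Delta v_s$. The variations $v_s+\varepsilon\phi$ show that $|g_s|\le s$. The variation $(1+\varepsilon)v_s$ gives $\operatorname{Re}\int\bar g_sv_s=s\int|v_s|$. Hence $g_s=sv_s/|v_s|$ almost everywhere on $\{v_s\neq0\}$. By elliptic regularity, $v_s\in W^{2,q}(D_0)$ for all $q<\infty$.

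Comparing the functionals for $s$ and $s'$ gives $\|\nabla(v_s-v_{s'})\|_2^2\le|s-s'|\,\|v_s-v_{s'}\|_1$. So $s\mapsto g_s$ is weakly continuous in $L^2$, and therefore measurable.

*Comparison principle.* Suppose $V\in W^{2,2}(D_0)$, $V\ge0$ and $-\Delta V\ge p-s$. Then $|v_s|\le V$. Indeed, on the open set $\{|v_s|>V\}$,
$$\Delta|v_s|\ge\operatorname{Re}\big(\bar v_s\Delta v_s\big)/|v_s|\ge s-p\ge\Delta V,$$
so this set is empty by the maximum principle.

Let $u_s$ be the minimizer with datum $p$ in place of $g$. Replacing $u_s$ by $|u_s|$ does not increase the functional, so $u_s\ge0$. Put $\Omega_s=\{u_s>0\}$. Then $-\Delta u_s\ge p-s$, with equality on $\Omega_s$. The comparison principle gives
$$|v_s|\le u_s\le u_{s'}\le U\qquad(1\le s'\le s).$$
Thus the sets $\Omega_s$ decrease, and $u_s,v_s$ extend by zero to compactly supported functions in $W^{2,2}(\mathbb C)$.

Both functions vanish outside $\Omega_s$, so their second derivatives vanish almost everywhere there. Since $g_s-g=\Delta v_s$ and $Sg_s-Sg=4\partial^2v_s$, this proves (a). Integrating $\Delta u_s=(s-p)\chi_{\Omega_s}$ proves (b).

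For the lower bound in (c), let $s>\tau(x)$, so that $u_s(x)=0$. Let $G(y)=\frac1{2\pi}\log^+\frac{2\rho}{|y-x|}$. Green's formula gives
$$\int G\,(p-s)\le\int G\,(-\Delta u_s)\le u_s(x)=0.$$
Since $\int G=\rho^2$, we get $\langle p\rangle_{B(x,\rho)}\le2s/\log2\le3s$.

For the upper bound, let $x\in\Omega_s$. Choose a smoothly bounded domain $D$ with $x\in D\Subset\Omega_s$ and $u_s<u_s(x)/2$ on $\partial D$. Now let $G$ be the Green function of $D$ with pole $x$, extended by zero. Green's formula gives $\int G\,(p-s)>0$.

The function $G$ is subharmonic away from $x$, so $G(y)\le\langle G\rangle_{B(y,|y-x|/2)}$. If $\zeta$ lies in this last disc, then $\frac23|\zeta-x|\le|y-x|\le2|\zeta-x|$. By Fubini's theorem,
$$s\int G<\int Gp\le\int G(\zeta)\,\frac{9}{\pi|\zeta-x|^2}\Big(\int_{B(x,2|\zeta-x|)}p\Big)\,dA(\zeta)\le36\,Mp(x)\int G .$$
This proves (c). ∎

**Proposition 7.** *Let $0<\kappa<1$, and let $\eta\in L^2(\mathbb C)$ satisfy $|\eta|\le1$. Call a disc $B=B(x,r)$* heavy *if $\langle p\rangle_B>\kappa Mp(x)$, and put*
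$$\omega(x)=\sup\big\{\langle|S\eta-S\eta(x)|\rangle_B:\ B=B(x,r)\text{ heavy}\big\}.$$
*Then, with $c,C>0$ depending only on $\kappa$,*
$$\operatorname{Re}\int g\,S\eta+c\int\omega^2p\ \le\ \int p\log^+Mp+C\int p+\tfrac12\|\eta\|_2^2 .$$

*Proof.* **Step 1: the inequality with a deficit.** Put $\xi_s=\chi_{\Omega_s}Sg_s$. By Lemma 6(a) and the isometry property,
$$\int_{\mathbb C\setminus\Omega_s}|Sg|^2+\|\xi_s\|_2^2=\|g_s\|_2^2\le s^2|\Omega_s|+\int_{\mathbb C\setminus\Omega_s}p^2 .\tag{3.1}$$
By Lemma 6(b),
$$\int(\tau-1)=\int_1^\infty|\Omega_s|\,ds=\int p\log\tau .$$
Integrate (3.1) against $s^{-2}ds$ over $[1,\infty)$. Since $p\le Mp\le3\tau$ almost everywhere, we obtain
$$\int\frac{|Sg|^2}\tau+\int_1^\infty\|\xi_s\|_2^2\frac{ds}{s^2}\le\int p\log\tau+3\int p .$$
Define the deficit
$$\mathcal D=\int\frac{|Sg-\tau\bar\eta|^2}{\tau}+\int_1^\infty\|\xi_s\|_2^2\frac{ds}{s^2}.$$
Expand the square and use $\int|\eta|^2\tau\le\|\eta\|_2^2+\int(\tau-1)$. This gives
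$$2\operatorname{Re}\int g\,S\eta+\mathcal D\le2\int p\log\tau+3\int p+\|\eta\|_2^2 .$$
Since $\log\tau\le\log^+Mp+\log36$, it remains to prove
$$\int\omega^2p\le C\int p+C\mathcal D.\tag{3.2}$$

**Step 2: what the deficit controls.** For $n\ge0$ put
$$\eta_n=\eta\min(1,2^{-n}\tau),\qquad G_n=\int_{2^n}^\infty g_s\frac{ds}{s^2},\qquad e_n=SG_n-\bar\eta_n .$$
Lemma 6(a) gives
$$|G_n|\le\log^+(2^{-n}\tau)+3,\qquad e_n=\frac{Sg-\tau\bar\eta}{\max(\tau,2^n)}+\int_{2^n}^\infty\xi_s\frac{ds}{s^2}.\tag{3.3}$$
We have $\sum_n2^n\max(\tau,2^n)^{-2}\le4/\tau$. By the Cauchy–Schwarz inequality,
$$2^n\Big\|\int_{2^n}^\infty\xi_s\frac{ds}{s^2}\Big\|_2^2\le2\cdot2^{n/2}\int_{2^n}^\infty\|\xi_s\|_2^2\frac{ds}{s^{5/2}} .$$
Summing over $n$ yields
$$\sum_{n\ge0}2^n\|e_n\|_2^2\le C\mathcal D.\tag{3.4}$$
Conjugating the definition of $e_n$ and applying $S$, we also get
$$S\eta_n=\bar G_n-S\bar e_n.\tag{3.5}$$

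**Step 3: oscillation on heavy discs.** Given $x$, let $n=n(x)$ be the largest integer with $2^n\le\max(1,\kappa Mp(x)/27)$. Then $Mp(x)\le C2^n$.

Let $B=B(x,r)$ be heavy. For $y\in2B$ we have $Mp(y)\ge\frac19\langle p\rangle_B$, so $\tau(y)\ge2^n$ by Lemma 6(c). Hence $\eta-\eta_n$ vanishes on $2B$. It is also bounded by $1$. The kernel of $S$ has gradient $O(|z|^{-3})$, so the oscillation of $S(\eta-\eta_n)$ on $B$ is at most $C$.

By Lemma 6(c) and (2.1), we have $\tau(x)\le C2^n$ and
$$|\{y\in B:\tau(y)>t2^n\}|\le C|B|/t\qquad(t\ge1).$$
Therefore (3.3) gives $|G_n(x)|+\langle|G_n|\rangle_B\le C$. Together with (3.5), this shows that almost everywhere
$$\omega(x)\le C+2M\big(|S\bar e_{n(x)}|\big)(x).$$
Finally, $p(x)\le C2^{n(x)}$ almost everywhere, and $M$ is bounded on $L^2$. So
$$\int\omega^2p\le C\int p+C\sum_n2^n\|e_n\|_2^2 .$$
By (3.4), this proves (3.2). ∎

## 4. An entropy inequality

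**Proposition 8.** *Let $F$ be the principal solution with coefficient $\mu\in C_c^\infty(3\mathbb D)$, $|\mu|\le k$. Every bounded probability density $p$ vanishing outside $2\mathbb D$ satisfies*
$$\int N(\log F_z)\,p\le\int p\log Mp+C .$$

*Proof.* **The flow.** Put $T=\frac12\log K$, so that $\tanh T=k$. For $0\le t\le T$, let $F_t$ be the principal solution with coefficient $\mu_t=(\tanh t)\mu/k$. Let $J_t$ be its Jacobian, and let $q_t=\log\partial F_t$. Thus $q_0=0$ and $q_T=\log F_z$.

The vector field $V_t=\dot F_t\circ F_t^{-1}$ is smooth. Near infinity it is holomorphic and tends to zero. Hence $\partial V_t=S\eta_t$, where $\eta_t=\bar\partial V_t$. Differentiating $\dot F_t=V_t\circ F_t$ in $z$ and $\bar z$ gives
$$\eta_t\circ F_t=\frac{\dot\mu_t}{1-|\mu_t|^2}\,\frac{\partial F_t}{\overline{\partial F_t}},\qquad \dot q_t=(S\eta_t)\circ F_t+(\eta_t\circ F_t)\,\bar\mu_t\frac{\overline{\partial F_t}}{\partial F_t}.$$
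It follows that $|\eta_t|\le1$ and $\|\eta_t\|_2^2\le9\pi$. We also have
$$|\dot q_t-(S\eta_t)\circ F_t|\le1,\qquad \partial_t\log J_t=2\operatorname{Re}(S\eta_t)\circ F_t,\qquad|2\operatorname{Re}q_t-\log J_t|\le C.\tag{4.1}$$

**The exponent.** Choose a measurable $\beta(z)\in\partial\mathcal E$ with $\operatorname{Re}(\beta q_T)=N(q_T)$. Let $\beta_t(z)$ solve
$$\dot\beta_t=2|\beta_t|,\qquad\beta_T=\beta .$$
This solution moves horizontally. The time it needs to go from $\beta-2$ to $\beta$ is
$$\int_0^2\frac{ds}{2|\beta-s|}=\frac12\log\frac{|\beta|+|\beta-2|+2}{|\beta|+|\beta-2|-2}=T .$$
Hence $\beta_0=\beta-2$, and
$$\int_0^T|\beta_t|\,dt=1,\qquad \frac1k-1\le|\beta_t|\le\frac1k+1.\tag{4.2}$$

**The maximal function along the flow.** For $z\in2\mathbb D$ put
$$m_t(z)=\sup_{r>0}\frac{\int_{B(z,r)}p}{|F_t(B(z,r))|},\qquad \Phi_t(z)=\log\big(J_t(z)m_t(z)\big).$$
Then $\Phi_0=\log Mp$. Taking $r=4$ shows that $m_t\ge1/(36\pi)$.

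We can write $\Phi_t(z)=\sup_r\phi_r(t)$, where $r$ runs over the rationals with $\int_{B(z,r)}p>0$ and
$$\phi_r(t)=\log\frac{J_t(z)\int_{B(z,r)}p}{|F_t(B(z,r))|}.$$
By (4.1),
$$\phi_r'(t)=2\operatorname{Re}\Big(S\eta_t(F_t(z))-\langle S\eta_t\rangle_{F_t(B(z,r))}\Big).\tag{4.3}$$
Define the measurable function
$$\Theta_t(z)=\sup\{|\phi_r'(t)|:\ \phi_r(t)>\Phi_t(z)-1\}.$$
We claim that
$$\Phi_t(z)\le\log Mp(z)+\int_0^T\Theta_s(z)\,ds\qquad(0\le t\le T).\tag{4.4}$$

Since $\mu$ is smooth, all the $\phi_r$ have a common Lipschitz constant $\Lambda$ in $t$, and so does $\Phi$. Let $0\le t-t'\le1/(4\Lambda)$, and choose $r$ with $\phi_r(t)>\Phi_t-\varepsilon$, where $\varepsilon<1/2$. Then $\phi_r(s)>\Phi_s-1$ throughout $[t',t]$. Therefore
$$\Phi_t-\varepsilon\le\Phi_{t'}+\int_{t'}^t\Theta_s\,ds .$$
Let $\varepsilon\to0$ and sum over a partition of $[0,t]$. This proves (4.4). The constant $\Lambda$ plays no further role.

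**Applying Proposition 7.** Put $g=(\beta_tp/J_t)\circ F_t^{-1}$. By quasisymmetry, $F_t(B(z,r))$ lies between two discs of comparable radii centred at $F_t(z)$. With (4.2), this gives
$$M|g|(F_t(z))\asymp m_t(z).$$

Suppose that $\phi_r(t)>\Phi_t(z)-1$. Let $B'$ be the smallest disc centred at $F_t(z)$ that contains $F_t(B(z,r))$. Then $|B'|\le C|F_t(B(z,r))|$ and $\langle|g|\rangle_{B'}\ge c\,m_t(z)$. So $B'$ is heavy for $|g|$, with some $\kappa=\kappa(K)$. By (4.3),
$$\Theta_t(z)\le C\,\omega(F_t(z)),$$
where $\omega$ is formed with $g$ and $\eta_t$. Proposition 7 and a change of variables now give
$$\operatorname{Re}\int\beta_t\,\big((S\eta_t)\circ F_t\big)\,p\le\int|\beta_t|\,p\log m_t-c\int\Theta_t^2\,p+C.\tag{4.5}$$

**Conclusion.** By (4.1) and the equation for $\beta_t$,
$$\partial_t\operatorname{Re}(\beta_tq_t)\le|\beta_t|\log J_t+\operatorname{Re}\big(\beta_t\,(S\eta_t)\circ F_t\big)+C.$$
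Combining this with (4.5), we get
$$\frac d{dt}\int\operatorname{Re}(\beta_tq_t)\,p\le\int\big(|\beta_t|\Phi_t-c\,\Theta_t^2\big)\,p+C .$$
Integrate over $[0,T]$ and use (4.2) and (4.4):
$$\int N(q_T)\,p\le\int p\log Mp+\int p\int_0^T(\Theta_t-c\,\Theta_t^2)\,dt+C .$$
Since $\Theta-c\Theta^2\le1/(4c)$, the proposition follows. ∎

## 5. Proof of Theorem 1

**Step 1: constructing the measure.** Let $F$ be as in Proposition 8, and put $w=e^{N(\log F_z)}$. This function is bounded, and $w\ge1$ because $0\in\mathcal E$. Let
$$E_n=\{z\in2\mathbb D:2^n\le w(z)<2^{n+1}\}.$$
Only finitely many $E_n$ are nonempty. By downward induction on $n$, define
$$A_n=\Big\{z\in E_n:\ M\Big(\sum_{j>n}2^j\chi_{A_j}\Big)(z)\le2^n\Big\},\qquad a=\sum_{n\ge0}2^n\chi_{A_n}.$$

On $E_n\setminus A_n$ we have $Ma>2^n$ by definition. Almost everywhere on $A_n$ we have $Ma\ge a=2^n$. Hence
$$w\le2Ma\quad\text{almost everywhere in }2\mathbb D.\tag{5.1}$$
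In particular, $\|a\|_1>0$.

The sets $A_j$ are disjoint, so $\sum_{j\le n}2^j\chi_{A_j}\le2^n$. Thus $Ma\le2^{n+1}\le2w$ on $A_n$. Apply Proposition 8 to $p=a/\|a\|_1$:
$$\int p\log w\le\int p\log\frac{2w}{\|a\|_1}+C .$$
This shows that $\|a\|_1\le C$.

**Step 2: positive scales.** Let $z\in\mathbb D$, $r\le1$ and $B=B(z,r)$. The function $N$ is Lipschitz. So by (Q3), the inequality $e^{N(\mathcal L_F(z+r,z))}\le Cw(y)$ holds for $y$ in at least three quarters of $B$. By (2.1), the inequality $Ma(y)\le CM_ra(z)$ also holds on at least three quarters of $B$. Together with (5.1), this gives
$$e^{N(\mathcal L_F(z+r,z))}\le CM_ra(z).\tag{5.2}$$

**Step 3: removing smoothness.** Let $f$ be normalized, and let $F$ be the principal solution with coefficient $\mu_f\chi_{3\mathbb D}$. Approximate this coefficient almost everywhere by $\mu_j\in C_c^\infty(3\mathbb D)$ with $|\mu_j|\le k$. Let $F_j$ and $a_j$ be the corresponding maps and densities.

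Along a subsequence, $a_j\,dA$ converges weakly to a measure $\nu_0$ on $B(0,2)$ of mass at most $C$. Upper semicontinuity on closed discs gives $\limsup_jM_ra_j(z)\le M_r\nu_0(z)$. By (Q2), inequality (5.2) therefore holds for $F$ with $\nu_0$ in place of $a$. In particular, $\nu_0\ne0$.

**Step 4: normalization.** Write $f=\varphi\circ F$, where $\varphi$ is conformal on $F(3\mathbb D)$. For a suitable branch,
$$\mathcal L_f(z,w)-\mathcal L_F(z,w)=\mathcal L_\varphi(F(z),F(w))\qquad(z,w\in3\mathbb D).$$
The hyperbolic diameter of $F(B(0,2))$ in $F(3\mathbb D)$ is at most $C$. By (Q4), applied in each variable, the right-hand side has oscillation at most $C$ for $z,w\in B(0,2)$. At $(1,0)$ it equals $-\mathcal L_F(1,0)$, which is bounded by the compactness in (Q2).

Thus $|\mathcal L_f-\mathcal L_F|\le C$ for $z,w\in B(0,2)$, and the theorem holds with $\nu=\nu_0/\nu_0(\mathbb C)$. Letting $r\to0$ gives the bound for $f_z$. ∎

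The same factorization gives local versions of our upper bounds for quasiconformal maps between arbitrary domains.

## 6. Upper bounds for Hausdorff measures

Let $\nu$ be the measure from Theorem 1 and let $h$ be a gauge. Put
$$\delta(z)=\limsup_{r\to0}\frac{r^2M_r\nu(z)}{h(r)}.$$
We claim that
$$\mathcal H^h\{\delta>t\}\le\frac{100}{\pi t}.\tag{6.1}$$

If $\delta(z)>t$, there are $r_j\to0$ and $\rho_j\ge r_j$ with
$$\frac{\nu(B(z,\rho_j))}{\pi\rho_j^2}>t\,\frac{h(r_j)}{r_j^2}\ge t\,\frac{h(\rho_j)}{\rho_j^2}.$$
The middle term tends to infinity, so $\rho_j\to0$. By the $5r$-covering lemma, there are disjoint discs $B_i$ of this kind, with arbitrarily small radii $\rho_i$, such that the discs $5B_i$ cover $\{\delta>t\}$. Then
$$\sum_i h(10\rho_i)\le100\sum_i h(\rho_i)\le\frac{100}{\pi t},$$
which proves (6.1).

**Upper bound in Theorem 3.** This follows at once from Theorem 1 and (6.1).

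**Corollary 4(a).** The function $N$ is positively homogeneous and $(1+1/k)$-Lipschitz, and $N(1-\lambda)=2-d$. At each point of the set in question we therefore have $r^2W(z,r)\ge e^{-(1+1/k)A}r^d$ along a sequence $r\to0$. Apply Theorem 3.

**Upper bound in Corollary 4(b).** The map $(f-f(0))/(f(1)-f(0))$ is normalized and $L^2$-quasiconformal. It satisfies $|\operatorname{Re}\ell|\le2\log L$ and $\operatorname{Im}\ell=\theta$. For $K=L^2$ we have $1\pm ib\in\partial\mathcal E$, so $W\ge L^{-2}e^{b|\theta|}$. Apply Theorem 3.

**Proof of Theorem 5.** Since $h_K(R(r))/R(r)^2=(h(r)/r^2)^{1/K}$, the function $h_K$ is a gauge. Theorem 1 with $\beta=2K/(K-1)$, together with quasisymmetry, gives
$$\operatorname{diam}f(B(z,5r))\le Cr\,(M_r\nu(z))^{(K-1)/2K}.$$
Hence, for $z\in\mathbb D$, $r\le1$ and $t\ge1$,
$$M_r\nu(z)\le t\,\frac{h(r)}{r^2}\quad\Longrightarrow\quad h_K\big(\operatorname{diam}f(B(z,5r))\big)\le Ct^{1-1/K}h(r).\tag{6.2}$$

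Any set $A\subset\mathbb D\cap\{\delta<t\}$ is the increasing union of the sets on which the hypothesis of (6.2) holds for all $r\le1/j$. Covering these sets gives
$$\mathcal H^{h_K}(f(A))\le Ct^{1-1/K}\mathcal H^h(A).\tag{6.3}$$

Next we show that the image of $Z=\mathbb D\cap\{\delta=\infty\}$ is null. Fix $t>\max(1,1/h(1))$ and $z\in Z$. The function $r\mapsto M_r\nu(z)$ is continuous, so there is a largest $r_z<1$ with $M_{r_z}\nu(z)=th(r_z)/r_z^2$. For $r_z<\rho\le1$ we have
$$M_\rho\nu(z)<th(\rho)/\rho^2\le M_{r_z}\nu(z).$$
The supremum defining $M_{r_z}\nu(z)$ is therefore attained at the radius $r_z$, that is, $\nu(B(z,r_z))=\pi t\,h(r_z)$. By the $5r$-covering lemma and (6.2), the $h_K$-content of $f(Z)$ is at most $Ct^{-1/K}$. Letting $t\to\infty$ gives $\mathcal H^{h_K}(f(Z))=0$.

Finally, fix $t\ge1$. Split $E\setminus Z$ into the part where $\delta<t$ and the parts where $2^jt\le\delta<2^{j+1}t$, $j\ge0$. By (6.1) and (6.3),
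$$\mathcal H^{h_K}(f(E))\le Ct^{1-1/K}\mathcal H^h(E)+Ct^{-1/K}.$$
Take $t=\max(1,1/\mathcal H^h(E))$, or let $t\to\infty$ if $\mathcal H^h(E)=0$. ∎

## 7. Lower bounds

**Proposition 9.** *Let $h$ be a gauge and let $|\lambda-1|=k|\lambda+1|$. There are a normalized $K$-quasiconformal map $f$ and a set $E\subset\mathbb D$ with $\mathcal H^h(E)\ge1/25$ such that every $z\in E$ has radii $r_n\to0$ with*
$$\Big|\ell(z,r_n)-\frac{1-\lambda}2\log\frac{h(r_n)}{r_n^2}\Big|\le C.\tag{7.1}$$
*If $\operatorname{Re}\lambda=1$, then $f$ is $\sqrt K$-bilipschitz.*

*Proof.* **The set.** We define discs $Q$, called cores, with radii $r_Q$ and weights $m_Q$. The root is $B(0,1)$, with weight $1$.

Given a core $Q$, fill its interior, up to a null set, with disjoint closed discs $D_i$ that avoid $0$. Choose their radii $R_i$ so small that
$$h(R_i/2)>m_i:=m_QR_i^2/r_Q^2 .$$
This is possible because $h(R)/R^2\to\infty$. The child $Q_i$ of $Q$ is concentric with $D_i$ and has weight $m_i$. Its radius $r_i<R_i/2$ is determined by $h(r_i)=m_i$.

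Let $E$ be the set of points that lie in a core of every generation. Since $\sum_i m_i=m_Q$, the weights define a probability measure $m$ on $E$. It has no atoms.

Let $X\subset E$ have small diameter $\rho>0$, and let $Q$ be the smallest core containing $X$. If $X$ meets $Q_i$, then it also meets the complement of $D_i$, so $R_i\le2\rho$. All such $D_i$ lie in one disc of radius $5\rho$. Hence
$$m(X)\le m_Q\min(1,25\rho^2/r_Q^2)\le25\,h(\rho).$$
The last step uses $m_Q=h(r_Q)$ and the monotonicity of $h(r)$ and $h(r)/r^2$. For the root it uses $\rho^2\le h(\rho)$, valid for small $\rho$. By the mass distribution principle, $\mathcal H^h(E)\ge1/25$.

**The map.** On $D_i=B(x_i,R_i)$ put
$$\psi_i(z)=x_i+(z-x_i)\Big(\frac{\max(|z-x_i|,r_i)}{R_i}\Big)^{\lambda-1}.$$
This is a $K$-quasiconformal self-map of $D_i$. It is the identity on $\partial D_i$ and a similarity on $Q_i$.

Let $f_0$ be the identity. Let $f_n=f_{n-1}\circ\psi_i$ on each disc $D_i$ of generation $n$, and $f_n=f_{n-1}$ elsewhere. The map $f_{n-1}$ is a similarity on these discs, so $f_n$ is $K$-quasiconformal, being a limit of maps with finitely many such modifications. The radii tend to zero and the maps are equicontinuous. Hence $f_n$ converges uniformly to a normalized $K$-quasiconformal map $f$.

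If $\operatorname{Re}\lambda=1$, all the $f_n$ preserve area. They are then $\sqrt K$-bilipschitz, and so is $f$.

The factors $(r_i/R_i)^{\lambda-1}$ telescope. Thus, on the boundary of a core $Q$, the map $f$ agrees with a similarity of derivative $(m_Q/r_Q^2)^{(1-\lambda)/2}$. It follows that
$$\mathcal L_f(z,w)=\frac{1-\lambda}2\log\frac{m_Q}{r_Q^2}\qquad(z,w\in\partial Q).$$
To see that this is the correct branch, replace $\lambda$ by $1+s(\lambda-1)$, $0\le s\le1$. This deforms the identity continuously to $f$ through normalized $K$-quasiconformal maps. Now (Q1) gives (7.1), with $r_n$ the radii of the cores containing $z$. ∎

**Lower bound in Theorem 3.** Let $\beta\in\partial\mathcal E$, which means that $k|\beta|-k^2\operatorname{Re}\beta=1-k^2$. The circle $|\lambda-1|=k|\lambda+1|$ has centre $\frac{1+k^2}{1-k^2}$ and radius $\frac{2k}{1-k^2}$. On this circle,
$$\max_\lambda\operatorname{Re}\beta(1-\lambda)=\frac{2k|\beta|-2k^2\operatorname{Re}\beta}{1-k^2}=2 .$$
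Apply Proposition 9 with the maximizing $\lambda$ and the gauge $At\,h$, where $A=A(K)$ is large. By (7.1), we have $r_n^2|e^{\beta\ell(z,r_n)}|\ge2t\,h(r_n)$ for all $z\in E$. Also $\mathcal H^h(E)\ge1/(25At)$. This completes the proof of Theorem 3. ∎

**Lower bound in Corollary 4(b).** Take $K=L^2$ and $\lambda=1+2i/b=1+i(L-1/L)$. Apply Proposition 9 with the gauge $Ae^{bs}h$, where $A=A(L)$ is large. The resulting map is $L$-bilipschitz. On $E$ it satisfies
$$|\theta(z,r_n)|\ge\frac1b\log\frac{h(r_n)}{r_n^2}+s+1,$$
and $\mathcal H^h(E)\ge e^{-bs}/(25A)$. ∎
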